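\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Well-posedness below the scaling threshold]
{Global well-posedness below the scaling threshold for an integrable equation with a $3\times 3$ Lax pair}
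\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the initial-value problem for an integrable quadratic derivative Schr\"odinger equation for all data whose spectral function is finite. These data include $H^{-1}\cap W^{-1,\infty}$ and thus reach half a derivative below the scaling-critical Sobolev space. Smooth approximate solutions converge in $C(\R;H^{-1})$ on the line, and they do so modulo translations on the circle.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the quadratic derivative Schr\"odinger equation
\begin{equation}\label{eq}
iq_t-\frac{1}{\sqrt3}q_{xx}+2\sqrt3\,\bar q\bar q_x=0
\end{equation}
on the line and on the circle. Its Lax pair, which is of size $3\times3$, comes from \cite{L}. Charlier and Lenells \cite{CL} proposed \eqref{eq} as a model for equations with such Lax pairs, and they later linked it to the ``good'' Boussinesq equation by a Miura transformation \cite{CLM}. Starting from a solitonless Schwartz class solution, they represented it by means of a Riemann--Hilbert problem and computed its long-time behavior. We take up the question that underlies such a representation: for which initial data does the Lax pair determine a solution at all?

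Gr\"unrock \cite{G} proved that \eqref{eq} is globally well-posed in $L^2$. The scaling $q\mapsto\lambda q(\lambda x,\lambda^2t)$ singles out $H^{-1/2}$ as the critical Sobolev space. For the classical dispersive equations with $2\times2$ Lax pairs, the sharp Sobolev results stay above the critical index: $H^{-1}$ for KdV \cite{KT,KV}, and $H^s$ with $s>-1/2$ for cubic NLS and mKdV on the line \cite{HKV}. For a recent small-data global theory of the ``good'' Boussinesq equation, see \cite{H}.

We show that the flow of \eqref{eq} extends well beyond the critical index. It is defined on the class $\X$ of all distributions that are limits of smooth potentials whose spectral function, evaluated at one point, stays bounded. This class has an explicit description: in $H^{-1}=L^2+\partial_xL^2$, one replaces the square in the second $L^2$ norm by the potential of the three-particle periodic Toda lattice. On the circle, $\X$ consists exactly of the potentials for which the Lax equation, in a natural gauge, has integrable coefficients. Theorem \ref{main} states that smooth solutions converge in $H^{-1}$, locally uniformly in time, whenever their initial data converge in $\X$; on the circle this holds modulo translations. No smallness and no spectral assumption are needed. The admissible data include all finite measures and the derivative of every bounded $L^2$ function.

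The proof uses compactness and uniqueness. Compactness comes from a conservation law. Two limits with the same initial data are then linked by an entire matrix function of the spectral parameter of minimal exponential type, and the task is to show that this matrix is constant. For a self-adjoint $2\times2$ system, one would turn to the ordering theorem of de Branges \cite{dB}. The present system is not self-adjoint, and its coefficients are too rough for the eigenfunctions to have asymptotic expansions. Our substitute is Lemma \ref{key}, which rests only on subharmonicity. It bounds the jumps of the logarithm of an eigenfunction by the reflection coefficients of a finite piece of the potential, and the length of this piece is controlled by the growth of the entire matrix. The resulting inequality improves itself until the matrix is a polynomial.

Several earlier ideas have influenced the argument. The positivity of the Lax equation for real spectral parameters was observed in \cite[Appendix A]{CL}; we combine it with the cone methods of Birkhoff \cite{Bi}, whose complex versions were developed in \cite{Ru}. The class $\X$ is a third-order counterpart of the Szeg\H{o} class of Bessonov and Denisov \cite{BD1}, who used that class to bound negative Sobolev norms of NLS solutions \cite{BD2}. The description of an integrable flow by entire matrices acting on Weyl functions is emphasized in \cite{Re}. Below a critical index, Jerrard and Smets \cite{JS} proved that smooth Schr\"odinger maps are stable in $L^2$ modulo translations, and G\'erard and Pushnitski \cite{GP} extended the flow of the nondispersive cubic Szeg\H{o} equation to $L^2$.

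Section \ref{mainsec} contains the statements. Section \ref{directsec} treats the direct problem, Section \ref{growthsec} proves the growth estimates, and Section \ref{proofsec} completes the proof of the theorem. The key lemma is proved in Appendix \ref{app}.

\section{Main results}\label{mainsec}
Let $\M$ stand for $\R$ or $\T=\R/\mathbb Z$. We call a potential \emph{smooth} if it lies in $H^\infty(\M)$, and we call a solution smooth if it lies in $C^\infty(\R;H^\infty(\M))$. Every smooth potential generates a unique smooth solution. Indeed, \eqref{eq} is globally well-posed in $L^2(\M)$ by \cite[Theorem 1.1]{G}, and regularity persists by the bilinear estimate \cite[Theorem 3.1]{G} with $s=0$ and the Leibniz rule.

Put $\omega=e^{2\pi i/3}$ and
\[
V(z)=\frac13\sum_{j=1}^3e^{6\re(\omega^jz)}-1,\qquad z\in\C.
\]
This function is convex, and
\begin{equation}\label{Vfacts}
V(z)\ge c|z|^2,\qquad V(z+z')\le C_A\big(V(z)+|z'|^2\big)\quad\text{if }|z'|\le A.
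\end{equation}

\begin{definition}
The class $\X(\M)$ consists of the distributions
\[
q=b+H_x,\qquad b,H\in L^2(\M),\qquad\int_\M V(H)\,dx<\infty.
\]
We write $q_n\to q$ in $\X$ if there are such decompositions with $b_n\to b$ and $H_n\to H$ in $L^2$ and $\int V(H_n)\to\int V(H)$.
\end{definition}

In that case $V(H_n)\to V(H)$ in $L^1$, by Scheff\'e's lemma. The mollifications of any $q\in\X$ are smooth and converge to $q$ in $\X$, by Jensen's inequality and Fatou's lemma.

Given a primitive $Q$ of $q\in\X$, set $m_j=e^{6\re(\omega^jQ)}$, with indices modulo $3$. Then $m_j\in L^1_{\rm loc}(\R)$ and $m_1m_2m_3=1$. We will see that the $x$-part of the Lax pair can be written as
\begin{equation}\label{xpart}
g_{j,x}=k\,m_j\,g_{j+1},\qquad j=1,2,3,
\end{equation}
and that for $k>0$ it has exactly one positive solution on $\R$, up to a factor. In terms of this solution, define the \emph{spectral function}
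\[
\E(k;q)=\int_\M\Big(\frac13\sum_{j=1}^3\frac{m_jg_{j+1}}{g_j}-1\Big)dx\ge0.
\]
For Schwartz potentials, $e^{k\E(k)}$ is the entry $s^A_{33}(k)$ of the scattering matrix of \cite{CL}. On the circle, $e^{k+k\E(k)}$ is the largest Floquet multiplier. The following lemma is proved in Section \ref{Esec}.

\begin{lemma}[Characterization of $\X$]\label{Xlemma}\leavevmode
\begin{enumerate}[$(i)$]
\item A distribution belongs to $\X$ if and only if it is the distributional limit of smooth potentials $q_n$ with $\sup_n\E(1;q_n)<\infty$.
\item If smooth potentials $q_n$ converge in $\X$, then $\sup_n\E(k;q_n)$ is bounded for $k\ge1$ and tends to $0$ as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{main}
Let $q_0\in\X(\M)$, and let $q_n$ be any smooth solutions of \eqref{eq} such that $q_n(0)\to q_0$ in $\X$.
\begin{enumerate}[$(i)$]
\item If $\M=\R$, there is a function $q=q(\,\cdot\,;q_0)\in C(\R;H^{-1}(\R))$, depending only on $q_0$, such that
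\[
\lim_{n\to\infty}\,\sup_{|t|\le T}\|q_n(t)-q(t)\|_{H^{-1}(\R)}=0\qquad\text{for every }T>0.
\]
The squares $\bar q_n^2$ converge in $\mathcal D'(\R^2)$ to a limit depending only on $q_0$, and $q$ satisfies \eqref{eq} with this limit in place of $\bar q^2$.

\item If $\M=\T$, there is a continuous curve $q=q(\,\cdot\,;q_0)$ in the quotient of $H^{-1}(\T)$ by translations, depending only on $q_0$, such that
\[
\lim_{n\to\infty}\,\sup_{|t|\le T}\,\inf_{y\in\T}\|q_n(\cdot+y,t)-q(t)\|_{H^{-1}(\T)}=0\qquad\text{for every }T>0.
\]

\item In both cases, the map $q_0\mapsto q$ is sequentially continuous from $\X$ to the topologies above, and $q(t)\in\X$ for every $t$. For almost every $t$, the group law $q(t+t';q_0)=q(t';q(t))$ holds for all $t'\in\R$.
\end{enumerate}
\end{theorem}

The proof occupies Section \ref{proofsec}.

\begin{remark}\label{examples}
If $q\in H^{-1}\cap W^{-1,\infty}$, we may take $b=(1-\partial_x^2)^{-1}q$ and $H=-b_x\in L^2\cap L^\infty$. Hence the solution map is continuous in the $H^{-1}$ norm on bounded subsets of $W^{-1,\infty}$. In particular, $\X$ is contained in no $H^s$ with $s>-1$. Other examples are periodic fractional Gaussian noise of any Hurst index and, on the line, the distributions $c\,{\rm p.v.}\frac1x$ with $\min_j6\re(\omega^jc)>-1$.
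\end{remark}

Since $\X$ contains scale-invariant data, the theorem also describes the region $x=O(\sqrt t)$ as $t\to\infty$. This region is excluded in \cite{CL}; for regular, rapidly decaying data it is studied in \cite{WZ}.

\begin{corollary}
Let $q_0$ be a finite complex measure on $\R$ of total mass $c$. As $t\to\infty$, the distribution $\sqrt t\,q(\sqrt t\,\cdot,t)$ converges in $H^{-1}(\R)$ to the profile $q(1;c\delta)$ of the self-similar solution with initial data $c\delta$.
\end{corollary}

\begin{proof}
The measures $\lambda q_0(\lambda\,\cdot)$ are bounded in $W^{-1,\infty}$ and converge to $c\delta$ in $H^{-1}$ as $\lambda\to\infty$. The solution map commutes with scaling, so Remark \ref{examples} applies.
\end{proof}

\begin{remark}
Uniqueness in Theorem \ref{main} means uniqueness among limits of smooth solutions, as in \cite{KT,KV}. The class $\X$ is maximal in the sense of Lemma \ref{Xlemma}$(i)$; we do not prove that solutions fail to exist outside it. The null set in $(iii)$ consists of the times at which the densities $m_j$ of the approximating solutions concentrate. We expect the translations in $(ii)$ to be necessary, as they are in \cite{JS}, but we do not prove this.
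\end{remark}

\section{Direct scattering}\label{directsec}

\subsection{Lax pair}
Let $\one=(1,1,1)^T$, and let $\Pi y=y-\frac13(\sum_jy_j)\one$. We identify $z\in\C$ with the vector $(2\re(i\sqrt3\,\omega^{j+1}z))_{j=1}^3$ in the plane $\Pi\R^3$. Under this identification,
\[
V(y)=\frac13\sum_je^{y_{j+1}-y_j}-1.
\]
We write $h$ for the vector corresponding to $Q$ and $a=h_x$ for the one corresponding to $q$, so that $m_j=e^{h_{j+1}-h_j}$.

For a smooth solution we choose the primitive so that
\begin{equation}\label{Qt}
Q_t=-\tfrac{i}{\sqrt3}Q_{xx}+i\sqrt3\,\bar q^2.
\end{equation}
This reads $h_{j,t}=a_j^2-\frac13|a|^2+\frac13(a_{j+2}-a_{j+1})_x$, and therefore
\begin{equation}\label{mt}
m_{j,t}+(a_{j+2}m_j)_x=0.
\end{equation}
Equation \eqref{mt} is the compatibility condition of
\begin{equation}\label{lax}
g_{j,x}=km_jg_{j+1},\qquad g_{j,t}=k^2m_jm_{j+1}g_{j+2}-ka_{j+2}m_jg_{j+1}.
\end{equation}
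This is the Lax pair of \cite{CL} after a discrete Fourier transform and a diagonal gauge transformation. Let $G(x,t,k)$ be the matrix solution of \eqref{lax} with $G(0,0,k)=I$. It is entire in $k$, and with $\mathcal A=\diag(\omega,\omega^2,1)$,
\begin{equation}\label{Gprop}
\begin{gathered}
\det G=1,\qquad G|_{k=0}=I,\qquad G(\omega k)=\mathcal A^{-1}G(k)\mathcal A,\\
\log\|G\|=O(|k|^2)\quad\text{as }k\to\infty.
\end{gathered}
\end{equation}

\subsection{The Weyl solutions}
Let
\[
\Sigma_\pm=\{k\ne0:|\arg(\pm k)|<\pi/3\},\qquad\Sigma=\Sigma_+\cup\Sigma_-,\qquad\Gamma=\R\cup\omega\R\cup\omega^2\R.
\]
For $k\in\Sigma_\pm$ put $\vartheta=\arg(\pm k)$. Let $\mathcal C_k$ be the set of column vectors $y$ with nonzero entries such that each $\arg(y_{j+1}/y_j)$ lies in the closed interval with endpoints $-\vartheta$ and $2\vartheta$. These three arguments necessarily add up to zero. Let $\mathcal C_k^*$ be the set of row vectors $\psi$ satisfying the same condition for the ratios $\psi_j/\psi_{j+1}$. Both sets contain the positive vectors and are invariant under positive diagonal matrices. The three numbers $\psi_jy_j$ lie in an angle of opening $3|\vartheta|<\pi$, so
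\begin{equation}\label{angle}
\cos(3\vartheta/2)\sum_j|\psi_jy_j|\le|\psi y|,\qquad y\in\mathcal C_k,\quad\psi\in\mathcal C_k^*.
\end{equation}
We denote by $\Phi(x',x,k)$ the transfer matrix of \eqref{xpart} from $x$ to $x'$.

\begin{lemma}\label{weyl}
Let $q\in\X$.
\begin{enumerate}[$(a)$]
\item For real $k\ne0$, the system \eqref{xpart} and its adjoint $\phi_{j,x}=-km_{j-1}\phi_{j-1}$ have positive solutions $g$ and $\phi$ on $\R$, unique up to factors.
\item The ratios of their entries extend analytically to $k\in\Sigma$, with $g\in\mathcal C_k$ and $\phi\in\mathcal C_k^*$. Moreover, $\Phi(x',x,k)$ maps positive vectors into $\mathcal C_k$ if $k\in\Sigma_\pm$ and $\pm(x'-x)\ge0$.
\item If $q_n\in\X$ and the corresponding densities converge to $m_j$ in $L^1_{\rm loc}$, then these ratios converge for every $x$ and every $k\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By reversing $x$ and the order of the indices, it suffices to treat $g$ and $k\in\Sigma_+$.

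For $k>0$ and $x<x'$, the matrix $\Phi(x',x,k)$ has positive entries. By Birkhoff's theorem \cite{Bi}, such a matrix maps the positive cone onto a set of finite diameter in Hilbert's projective metric, and contracts this metric by a factor less than $1$ which is a continuous function of its cross ratios. For the matrices $\Phi(n+1,n,k)$, $n\in\mathbb Z$, the factors stay away from $1$. On the circle they are all equal; on the line, suitable constant multiples of the $m_j$ tend to $1$ in $L^1(n,n+1)$ as $|n|\to\infty$. Thus the nested cones $\Phi(x,-n,k)[0,\infty)^3$ shrink to a ray. This proves $(a)$, and also $(c)$ for real $k$.

Let now $0<\vartheta<\pi/3$, and let $y$ solve \eqref{xpart} with a positive initial value. Put $z_j=ky_{j+1}/y_j$. The angles $\theta_j=\arg z_j$ start at $\vartheta$, have the constant sum $3\vartheta<\pi$, and satisfy
\[
\theta_{j,x}=m_{j+1}|z_{j+1}|\sin\theta_{j+1}-m_j|z_j|\sin\theta_j.
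\]
Hence they remain in $(0,3\vartheta)$ as $x$ increases, as long as no entry of $y$ vanishes. At a first zero $x_1$ there would be a $j$ with $y_j(x_1)=0\ne y_{j+1}(x_1)$. Then $1/z_j\sim-\int_x^{x_1}m_j$ as $x\uparrow x_1$, so $\theta_j\to\pi$, which is impossible. Therefore $y\in\mathcal C_k$. Negative $\vartheta$ is handled by conjugation.

Consequently, the logarithms of the ratios of the entries of $\Phi(x,-n,k)\one$ have bounded imaginary parts on $\Sigma_+$. They converge for $k>0$, so Vitali's theorem gives $(b)$. It gives the rest of $(c)$ in the same way.
\end{proof}

For $k\in\Sigma$ we normalize $\phi$ by $\phi g=1$ and write
\[
g_j=e^{W+v_j},\qquad\sum_jv_j=0,\qquad u=h+v,\qquad\rho_j=e^{u_{j+1}-u_j}=\frac{m_jg_{j+1}}{g_j},
\]
where $W$ and $v$ are analytic in $k$ and real for real $k$. Then \eqref{xpart} becomes
\begin{equation}\label{ric}
W_x=k(1+V(u)),\qquad v_x=k\Pi\rho,\qquad a=u_x-k\Pi\rho,
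\end{equation}
and $\E(k)=\int_\M V(u)\,dx$. For real $k$,
\begin{equation}\label{rhobound}
|\rho-\one|\le C\big(V(u)^{1/2}+V(u)\big),\qquad|v_x|\le C|W_x|.
\end{equation}

\subsection{Proof of Lemma \ref{Xlemma}}\label{Esec}
Put $F(y)=\log(\frac13\sum_je^{y_j})$, so that $0\le F(y)\le|y|$ for $y\in\Pi\R^3$.

\begin{lemma}\label{lyap}
Let $q$ be smooth, let $k>0$, and suppose $a=b+H_x$ on $[x_1,x_2]$. Then
\[
\int_{x_1}^{x_2}V(u)\,dx\le C\int_{x_1}^{x_2}\Big(V(H)+\frac{|b|^2}{k^2}\Big)dx-\frac2k\Big[F(u-H)\Big]_{x_1}^{x_2}.
\]
\end{lemma}

\begin{proof}
Let $y=u-H$, $p_j=e^{y_j}/\sum_ie^{y_i}$, and $M_j=e^{H_{j+1}-H_j}$. Since $y_x=b+k\Pi\rho$ and $p_j\rho_j=M_jp_{j+1}$,
\[
V(u)+\frac1k\partial_xF(y)=V(H)+\sum_j(M_j-1)(p_{j+1}-\tfrac13)+\frac1k\sum_j(p_j-\tfrac13)b_j.
\]
Here $|p_j-\frac13|\le C\min\{1,V(u)^{1/2}+V(H)^{1/2}\}$ and $|M_j-1|\le C(V(H)^{1/2}+V(H))$. So the right-hand side is at most $\frac12V(u)+CV(H)+C|b|^2/k^2$.
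\end{proof}

On the circle the boundary terms cancel over a period. On the line $u\to0$ as $|x|\to\infty$, by Lemma \ref{weyl}$(c)$ applied to translates, and $H\in L^2$. In both cases, smooth potentials satisfy
\begin{equation}\label{Ebound}
\E(k;q)\le C\int_\M\big(V(H)+k^{-2}|b|^2\big)dx.
\end{equation}

Suppose that $q_n\to q$ in $\X$, and let $\epsilon>0$. Approximating a truncation of $H$ boundedly, we find a smooth $\tilde H$ with $\int V(H-\tilde H)<\epsilon$. By \eqref{Vfacts} and dominated convergence, $\int V(H_n-\tilde H)<\epsilon$ for large $n$. Now \eqref{Ebound}, applied to $q_n=(b_n+\tilde H_x)+(H_n-\tilde H)_x$, gives $\E(k;q_n)\le C\epsilon+C_\epsilon k^{-2}$. For the finitely many remaining $n$ we use $H=0$. This proves $(ii)$, and by mollification also the necessity in $(i)$.

Conversely, suppose that $\E(1;q_n)$ is bounded, and use $a_n=u_{n,x}-\Pi\rho_n$ with $k=1$. Along a subsequence, $u_n\rightharpoonup u$ in $L^2$, and $\int V(u)<\infty$ by convexity. By \eqref{rhobound}, $\Pi\rho_n$ is bounded in $L^2+L^1$, so a further subsequence converges to the sum of an $L^2$ function and a finite measure. Finite measures belong to $L^2+\partial_x(L^2\cap L^\infty)$. By \eqref{Vfacts}, the limit of $q_n$ lies in $\X$. \qed

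\subsection{Time dependence}
Let $\mathcal H$ be the class of functions that are analytic on $\Sigma$ and real on $\R\setminus\{0\}$. If $k\notin\Gamma$, exactly one of the points $k,\omega k,\omega^2k$ lies outside $\Sigma$. We always extend $Z\in\mathcal H$ to $\C\setminus\partial\Sigma$ by the rule
\begin{equation}\label{zerosum}
Z(k)+Z(\omega k)+Z(\omega^2k)=0.
\end{equation}
This applies in particular to $W$.

For $k\notin\Gamma$, define a matrix $\Psi$ with columns indexed by $n=0,1,2$ as follows. If $\omega^nk\in\Sigma$, column $n$ is $\mathcal A^ng(\omega^nk)$. The remaining column is the cross product of the two corresponding rows $\phi(\omega^nk)\mathcal A^{-n}$. All three columns solve \eqref{xpart}.

\begin{lemma}\label{time}
Let $q$ be a smooth solution.
\begin{enumerate}[$(a)$]
\item We have $\det\Psi=\pm1$. If $\omega^nk\in\Sigma$, then row $n$ of $\Psi^{-1}$ is $\phi(\omega^nk)\mathcal A^{-n}$.
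\item One can choose $W(x,t,\cdot)\in\mathcal H$ so that $W(0,0,k)=0$ and $\Psi(x,t,k)=G(x,t,k)\Psi(0,0,k)$.
\item With this choice, $W(x,t,k)/k^2\to t$ as $k\to+\infty$. On the line, $W(x,t,k)-W(x,0,k)\to k^2t$ as $x\to\pm\infty$. In both geometries, $\E(k)$ is conserved.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(Sy)_j=y_{j+1}$. By \eqref{ric}, $u_x=a-k(1-S)u+kO(|u|^2)$ for small $u$, and the eigenvalues of $1-S$ on $\Pi\C^3$ are $\sqrt3e^{\pm i\pi/6}$. For large $k$ in a closed subsector of $\Sigma$, the contraction principle gives a solution of size $O(1/|k|)$ on all of $\R$, analytic in $k$ and real for real $k$. By Lemma \ref{weyl}$(a)$ and analyticity, it is our $u$. The adjoint system is treated in the same way.

Take $k$ large and near the bisector of one of the six components of $\C\setminus\Gamma$. Then $W_x(\omega^nk)=\omega^nk+O(1)$, and the real parts of these three rates are separated. The pairing of one of our two rows with the column of the other index is independent of $x$ and decays at one end of the line, so it vanishes. This gives $(a)$ for such $k$, and then for all $k\notin\Gamma$ by analyticity.

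For the same $k$, the matrix $\diag(e^{h_j})\Psi\diag(e^{-W(\omega^nk)})$ and its inverse are bounded in $x$. The $t$-equation for $(e^{h_j}g_j)_j$ also has coefficients that are bounded in $x$. It therefore preserves the three growth rates, and so it maps each column of $\Psi$ at time $0$ to a multiple of the same column at time $t$. Again this extends to all $k$. We normalize $g$ so that it solves \eqref{lax}. Two of the three multiples are then equal to $1$, and so is the third, because the determinant is constant. This proves $(b)$.

Finally, \eqref{lax} gives $W_t=\frac13\sum_j(k^2\rho_j\rho_{j+1}-ka_{j+2}\rho_j)$. This expression is $k^2+o(k^2)$ as $k\to+\infty$. On the circle it is periodic in $x$, and on the line it tends boundedly to $k^2$ as $|x|\to\infty$. Part $(c)$ follows.
\end{proof}

\subsection{Uniform bounds}
We measure errors by the function
\[
L(k)=\log(2+|k|)+\log^+\frac1{\dist(k,\Gamma)}.
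\]
By the mean value property, a harmonic function on $\Sigma$ which is $O(L)$ is $O(\log R)$ at $k=\pm R$ for $R\ge2$. Define $D=D(x,t)$ and $N=N(x,t,k)$ by
\begin{equation}\label{factor}
D=\diag\big(e^{v_j(x,t,1)}\big),\qquad\Psi=DN\diag\big(e^{W(\omega^nk)}\big).
\end{equation}

\begin{lemma}\label{frame}
Let $q$ be smooth. For $k\in\Sigma$, the moduli of the entries of $\hat g=e^{-W}D^{-1}g$ and $\hat\phi=e^W\phi D$ lie between $e^{-CL}$ and $e^{CL}$. For $k\notin\Gamma$, we have $\|N^{\pm1}\|\le e^{CL}$. Here $C$ depends only on an upper bound for $\E(1;q)$.
\end{lemma}

\begin{proof}
Fix $x$. By \eqref{rhobound}, the variation of $v(\cdot,1)$ on $[x-1,x+1]$ is bounded. Conjugation by the constant matrix $D(x)$ therefore turns the $m_j$ into densities bounded by $C\rho_j(\cdot,1)$, which have bounded integrals over this interval. Their product is $1$, so by H\"older's inequality their integrals over subintervals of length $1/2$ are also bounded below.

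It follows that the positive transfer matrices over $[x-1,x]$ and $[x,x+1]$ at $k=\pm1$ have all entries between $c$ and $C$ in this gauge. Hence the entries of $\hat g(x,\pm1)$ are mutually comparable, and so are those of $\hat\phi(x,\pm1)$.

The logarithms of the ratios of these entries have bounded imaginary parts on $\Sigma_\pm$. By the Schwarz--Pick lemma they change by $O(L(k))$ between $\pm1$ and $k$. The bounds on $\hat g$ follow since the product of its entries is $1$, and those on $\hat\phi$ follow from $\hat\phi\hat g=1$ and \eqref{angle}. The columns of $N$ are formed from $\hat g$ and from a cross product of rows $\hat\phi$, and $\det N=\pm1$.
\end{proof}

\subsection{The scattering data of an interval}
For $Z\in\mathcal H$ and $k\in\Sigma\setminus\R$, put
\[
JZ(k)=\re\big(Z(\omega^2k)-Z(\omega k)\big).
\]
Then $JZ(\bar k)=-JZ(k)$. For $s\in\R\setminus\{0\}$, the boundary value $JZ(s+i0)$ equals the jump $Z(\omega^2(s+i0))-Z(\omega^2(s-i0))$, because this jump is real by \eqref{zerosum}. By conjugation symmetry, it determines the jumps of $Z$ across all four rays of $\partial\Sigma$. The associated Cauchy kernel is
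\[
\mathsf C(k,s)=\frac{\sqrt3}{2\pi}\,\frac{k}{s^2+sk+k^2},\qquad s\in\R.
\]
Both $k$ and $\mathsf C(k,s)$ satisfy \eqref{zerosum}. For $k=re^{i\theta}$, a computation gives
\begin{equation}\label{JC}
Jk=\sqrt3\im k,\qquad J\mathsf C(k,s)=\frac{3\im k}{2\pi}\,\frac{s^4+r^4+2sr(s^2+r^2)\cos\theta}{|s^3-k^3|^2}.
\end{equation}
In particular, for $s\ne0$ the boundary value of $J\mathsf C(\cdot,s)$ is the unit mass at $s$.

\begin{lemma}\label{interval}
Let $q$ be smooth and $I=[x,x']$. There is a positive measure $\mu_I$ on $\R$ such that
\begin{equation}\label{PI}
P_I(k)=|I|k+\int_\R\mathsf C(k,s)\,d\mu_I(s)
\end{equation}
satisfies $|\re(W(x',k)-W(x,k)-P_I(k))|\le CL(k)$, with $C$ as in Lemma \ref{frame}.
\end{lemma}

\begin{proof}
Let $K=D(x')^{-1}\Phi(x',x,k)D(x)$, and define the entire functions
\[
\mathsf s=\tfrac13\one^TK\one,\qquad\mathsf s^A=\tfrac13\one^TK^{-1}\one.
\]
For $k\in\Sigma_+$ we have $K\one\in\mathcal C_k$, so $\mathsf s\ne0$ by \eqref{angle}. By \eqref{angle} and Lemma \ref{frame}, both $|\mathsf s|$ and
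\[
|\hat\phi(x')K\one|=|e^{W(x')-W(x)}\hat\phi(x)\one|
\]
are comparable to $\|K\one\|$ up to factors $e^{O(L)}$. Hence $\log|\mathsf s|=\re(W(x')-W(x))+O(L)$. The same argument applies to $\mathsf s^A$ on $\Sigma_-$. Thus the function $P\in\mathcal H$ equal to $\log\mathsf s$ on $\Sigma_+$ and to $-\log\mathsf s^A$ on $\Sigma_-$ satisfies the required estimate. It remains to show that $P$ has the form \eqref{PI}; from here on, constants may depend on $q$ and $I$.

Let $\hat K$ be the matrix of $K$ in the basis $\mathcal A^n\one/\sqrt3$, $n=0,1,2$. Then $\hat K_{nn}(k)=\mathsf s(\omega^nk)$. For real $k$, the cofactor identity used in \cite[Section 3.6]{CL} reads
\[
\mathsf s^A(k)=|\mathsf s(\omega k)|^2-|\hat K_{12}(k)|^2.
\]
Since $\mathsf s^A>0$ on $(-\infty,0]$, the function $\mathsf s$ has no zeros on $\partial\Sigma_+$, and
\[
JP(s+i0)=-\log\Big(1-\Big|\frac{\hat K_{12}(s)}{\hat K_{11}(s)}\Big|^2\Big)\ge0,\qquad s<0.
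\]
Exchanging $K$ and $K^{-1}$ gives $JP(s+i0)\ge0$ for $s>0$.

Gronwall's inequality, applied to $f_x=(kS+\diag a)f$ with $f_j=e^{h_j}g_j$, shows that $\re(P-|I|k)$ is bounded above on $\bar\Sigma_+$. It is bounded below on $[0,\infty)$, because $W_x\ge k$ and $u=O(1/k)$ for large $k>0$. The reversed bounds hold on $\bar\Sigma_-$ and $(-\infty,0]$. Now $JP\ge0$ shows that $\re(P-|I|k)$ is bounded on $\partial\Sigma$. By the Herglotz representation in each of the two sectors, it is bounded on $\Sigma$.

Set $d\mu_I=JP(s+i0)\,ds$. Then $P-P_I$ has no jumps and is $O(\log(2|k|/\dist(k,\partial\Sigma)))$. By the mean value property it is a bounded entire function, and by \eqref{zerosum} it vanishes.
\end{proof}

\section{Growth estimates}\label{growthsec}

\subsection{Chains}
The following definition isolates the properties of $W$ that we use.

\begin{definition}\label{chain}
A family $\{Z^x\}_{x\in\R}\subset\mathcal H$ is a \emph{chain with constant $A$} if the following hold.
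\begin{enumerate}[$(a)$]
\item The function $\max_n\re Z^x(\omega^nk)$ differs by at most $AL(k)$ from a subharmonic function $U^x$ on $\C$.
\item The function $|JZ^x(k)|$ differs by at most $AL(k)$ from a subharmonic function on $\Sigma$.
\item For each $I=[x,x']$, there is a function $P_I$ of the form \eqref{PI}, with $\mu_I\ge0$, such that $|\re(Z^{x'}-Z^x-P_I)|\le AL$.
\item For each $I=[x,x']$ and $R>0$, we have $E_R(I):=(Z^{x'}(R)-Z^x(R))/R-|I|\ge0$.
\end{enumerate}
We write $w^x(R)=\max_{|k|\le R}\max\{U^x(k),0\}$.
\end{definition}

\begin{lemma}\label{ischain}
For a smooth solution and fixed $y,t,t'$, the functions $Z^x=W(x,t',\cdot)-W(y,t,\cdot)$ form a chain whose constant depends only on an upper bound for $\E(1)$. Moreover, $w^x(R)=O(R^2)$ and $E_R(I)=\int_IV(u(x,t',R))\,dx$.
\end{lemma}

\begin{proof}
Let primes indicate evaluation at $(x,t')$, and evaluate unprimed quantities at $(y,t)$. The matrix
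\begin{equation}\label{Kfactor}
K=D'^{-1}G'G^{-1}D=N'\diag\big(e^{Z^x(\omega^nk)}\big)N^{-1}
\end{equation}
is entire, so $(a)$ holds with $U^x=\log\|K\|$. The matrix $K(I-\hat g\hat\phi)$ is analytic on $\Sigma$, and it is obtained from \eqref{Kfactor} by replacing the diagonal entry with index $n=0$ by zero. By \eqref{zerosum},
\[
2\log\|K(I-\hat g\hat\phi)\|+\re Z^x=|JZ^x|+O(L),
\]
which gives $(b)$. The remaining assertions follow from Lemma \ref{interval}, \eqref{ric}, and \eqref{Gprop}.
\end{proof}

In the rest of this section, constants depend only on $A$ unless stated otherwise, and $R\ge2$. Let
\[
\Omega=\{k\ne0:\dist(k,\partial\Sigma)\ge|k|/100\}.
\]
We record three elementary consequences of the definition.

First, $\mathsf C(R,s)$ is comparable to $R/(s^2+R^2)$, so
\begin{equation}\label{mubound}
\int_\R\frac{d\mu_I(s)}{s^2+R^2}\le CE_R(I)+C\frac{\log R}R.
\end{equation}
For $I=[x,x']$, $k\in\Omega$, and $|k|=R$, this implies
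\begin{equation}\label{shift}
\big|\re\big(Z^{x'}(k)-Z^x(k)-|I|k\big)\big|\le CRE_R(I)+C\log R.
\end{equation}

Second, \eqref{zerosum} and $(a)$ give $|\re Z^x(k)|\le2w^x(|k|)+2AL(k)$. If $Z\in\mathcal H$ satisfies $|\re Z|\le C(M+L)$ for $|k|\le R$, where $M\ge\log R$, then
\begin{equation}\label{modulus}
|Z(k)|\le CM\Big(\frac{R}{\dist(k,\partial\Sigma)}\Big)^{1/2},\qquad\frac R{100}\le|k|\le\frac{3R}4.
\end{equation}
To see this, integrate the gradient estimate for harmonic functions along circular arcs starting on the real axis. In particular, $JZ^x(s+i0)$ exists as a distribution on $\R\setminus\{0\}$. We denote its action by $\langle JZ^x,\chi\rangle$.

Third, let $z^x(R)=\log R+\max\{|\re Z^x(k)|:k\in\Omega,\ |k|=R\}$. The points of the circle $|k|=2R$ for which some $\omega^nk$ is outside $\Omega$ make up less than $1/24$ of that circle. Poisson's inequality therefore gives $w^x(R)\le Cz^x(2R)+\frac18w^x(2R)$. If $w^x(R)=O(R^2)$, iteration yields
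\begin{equation}\label{poisson}
w^x(R)\le C\sum_{i\ge1}8^{-i}z^x(2^iR).
\end{equation}

\subsection{The jump estimate}
Let $\mathcal T_R$ be the set of smooth functions $\chi$ supported in $\{R\le|s|\le4R\}$ with $|\chi|+R|\chi'|\le1$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{key}
There are constants $c_0,C_0,C>0$ with the following property. If $I=[x-\ell,x+\ell]$ satisfies
\[
\ell R\ge C_0\big(w^x(16R)+\log R\big)\qquad\text{and}\qquad E_R(I)\le c_0\ell,
\]
then for all $\chi\in\mathcal T_R$,
\[
|\langle JZ^x,\chi\rangle|\le\mu_I(\{R/2\le|s|\le5R\})+CR\big(\log R+\log^2(\ell R)\big).
\]
\end{lemma}

In the other direction, the jumps control the function.

\begin{lemma}\label{cauchy}
Let $R_1\ge2$, and let $\nu$ be a positive measure on $\{|s|\ge R_1/2\}$ such that
\[
|\langle JZ^x,\chi\rangle|\le\nu(\{R/2\le|s|\le5R\})\qquad\text{for all }R\ge R_1,\ \chi\in\mathcal T_R.
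\]
Put $w_1=w^x(4R_1)+\log R_1$. The following estimates hold for $k\in\Omega$ with $|k|=R\ge4R_1$.
\begin{enumerate}[$(a)$]
\item If $w^x(R)=O(R)$ and $\int s^{-2}d\nu<\infty$, there is a real number $\alpha$ such that
\[
|Z^x(k)-\alpha k|\le C\int\frac{R\,d\nu(s)}{s^2+R^2}+C\frac{R_1w_1}{R}.
\]
\item If $w^x(R)=O(R^2)$ and $\int|s|^{-3}d\nu<\infty$, there are real numbers $\alpha,\beta$ such that
\[
|Z^x(k)-\alpha k-\beta k^2|\le C\int\frac{R^2\,d\nu(s)}{s^2(|s|+R)}+C\frac{R_1w_1}{R}.
\]
\end{enumerate}
The right-hand sides are $o(R)$ and $o(R^2)$, respectively.
\end{lemma}

\begin{proof}
Let $\chi_0$ be a radial cutoff at scale $R_1$ which vanishes for $|k|\le R_1$ and equals $1$ for $|k|\ge2R_1$. In case $(a)$, put
\[
Y_1(k)=\langle JZ^x,\chi_0\,\mathsf C(k,\cdot)\rangle,\qquad Y_2(k)=\frac1\pi\int_\C\frac{Z^x(\zeta)\,\bar\partial\chi_0(\zeta)}{k-\zeta}\,d^2\zeta.
\]
In case $(b)$, replace $\mathsf C(k,s)$ by
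\[
\mathsf C(k,s)-\frac{\sqrt3}{2\pi}\frac k{s^2}=-\frac{\sqrt3}{2\pi}\frac{k^2(s+k)}{s^2(s^2+sk+k^2)}.
\]
A dyadic partition of unity shows that $Y_1$ is well defined and is bounded by the stated integral on $\Omega$. Off $\Omega$ the same bound holds with an additional factor $(|k|/\dist(k,\partial\Sigma))^2$. By \eqref{modulus}, $|Y_2|\le CR_1w_1/R$.

The function $\chi_0Z^x-Y_1-Y_2$ is analytic off $\partial\Sigma$ and near $0$, and its distributional boundary values on the two sides of each ray agree. Hence it is entire. It is bounded by a power of $|k|$ times $\dist(k,\Gamma)^{-2}$ for large $k$. Multiplying by $(k^6-R^6)^2$ and applying the maximum principle in $|k|\le R$, we see that it is a polynomial. Its growth on $\Omega$ bounds the degree by $1$ or $2$, respectively. Its coefficients are real by symmetry, and its constant term vanishes because all three summands satisfy \eqref{zerosum}. The last assertion follows by dominated convergence.
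\end{proof}

\subsection{Minimal type}

\begin{proposition}\label{minimal}
Let $x$ be a point at which a chain satisfies $w^x(R)=o(R)$. Suppose that for every $\epsilon>0$ there are $\ell_\epsilon,C_\epsilon>0$ such that
\begin{equation}\label{lebesgue}
E_R([x-\ell,x+\ell])\le\epsilon\ell+C_\epsilon\frac{\log R}R\qquad\text{for all }\ell\le\ell_\epsilon,\ R\ge2.
\end{equation}
Then $w^x(R)=O(\log R)$.
\end{proposition}

\begin{proof}
The function $B(R)=\sup_{R'\ge R}w^x(R')/R'$ decreases to $0$. Let $\lambda\ge4$, put $\epsilon=\min\{c_0/2,\lambda^{-2}\}$, and let $C_*$ be large in terms of $\lambda$ and $C_\epsilon$.

Suppose that $R_1$ is large and that $B:=B(R_1)\ge C_*R_1^{-1}\log R_1$. Put $\ell=17C_0B\le\ell_\epsilon$ and $I=[x-\ell,x+\ell]$. For every $R\ge R_1$ we have $E_R(I)\le2\epsilon\ell$, so Lemma \ref{key} applies at all these scales with the same interval $I$. We may thus use Lemma \ref{cauchy}$(a)$ with
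\[
d\nu=d\mu_I+C\big(\log(2|s|)+\log^2(2\ell|s|)\big)ds.
\]
Here $\alpha=0$, since $w^x(R)=o(R)$. By \eqref{mubound}, for $R\ge\lambda R_1$,
\[
\frac{z^x(R)}R\le C\epsilon B+C\,\frac{\log R+\log^2(\ell R)}R+C\frac{B}{\lambda^2}\le C\frac B{\lambda^2}.
\]
The last step holds by the choice of $C_*$, and the final constant $C$ is independent of $\lambda$. By \eqref{poisson}, $B(\lambda R_1)\le C\lambda^{-2}B(R_1)$.

Fix $\lambda\ge2C$. Whether or not the lower bound on $B(R_1)$ holds, we have for all large $R_1$
\[
\lambda R_1B(\lambda R_1)\le\tfrac12R_1B(R_1)+\lambda C_*\log R_1.
\]
Iteration gives $RB(R)=O(\log R)$.
\end{proof}

\subsection{Periodic chains}

\begin{proposition}\label{periodic}
Consider a chain such that $p=Z^{x+1}-Z^x$ is independent of $x$. Suppose that $E_R([0,1])\le\varepsilon(R)$ for a function $\varepsilon$ decreasing to $0$, that $w^0(R)=O(R^2)$, and that $Z^0(k)/k^2\to t\in[-T,T]$ as $k\to+\infty$.
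\begin{enumerate}[$(a)$]
\item There is an integer $\sigma$ such that $w^\sigma(R)\le CR^2$ for $R\ge1$ and $Z^\sigma(k)/k^2\to t$ as $k\to\infty$ in $\Omega$. Both $C$ and the rate of convergence depend only on $A$, $\varepsilon$, and $T$.
\item If $t=0$, there is a real $\alpha$ such that $Z^0(k)=\alpha k+o(k)$ as $k\to\infty$ in $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{mubound}, the measures $n^{-1}(1+s^2)^{-1}\mu_{[0,n]}$ are bounded and tight. Passing to a limit, we obtain
\[
p(k)=k+\int_\R\mathsf C(k,s)\,d\mu(s),\qquad\int_\R\frac{d\mu(s)}{s^2+R^2}\le C\varepsilon(R).
\]
We may therefore take $\mu_I=|I|\mu$ whenever $|I|$ is an integer.

Let $R_0\ge1$ and $\psi(R)=R+R^2/R_0$. Suppose that $\sigma\in\mathbb Z$ and $w^\sigma\le B\psi$ on $[R_1,\infty)$, where $B\ge1$, $R_1\ge4$, and $2\varepsilon(R_1)\le c_0$. At each scale $R\ge R_1$, apply Lemma \ref{key} with an integer $\ell$ comparable to $B\psi(R)/R$. The hypothesis of Lemma \ref{cauchy}$(b)$ then holds with
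\[
d\nu=CB\,\frac{\psi(|s|)}{|s|}\big(d\mu+\log^2|s|\,ds\big).
\]
Since $R^2\psi(s)\le s(s+R)\psi(R)$ for $s>0$, we find that
\begin{equation}\label{basic}
|Z^\sigma(k)-\alpha k-tk^2|\le CB\Big(\tilde\varepsilon(R_1)\psi(R)+\frac{R_1\psi(R_1)}R\Big)
\end{equation}
for $k\in\Omega$ with $|k|=R\ge4R_1$. Here $\tilde\varepsilon(R_1)=\varepsilon(R_1)+R_1^{-1}\log^2R_1$.

Let $R_*$ be large, to be fixed in a moment, and let $R_0\ge R_*$. As $p(R_0)-p(-R_0)$ is comparable to $R_0$, we can choose an integer $\sigma$ with
\begin{equation}\label{center}
|Z^\sigma(R_0)-Z^\sigma(-R_0)|\le CR_0.
\end{equation}
The number $B=\max\{1,\sup_{R\ge R_*}w^\sigma(R)/\psi(R)\}$ is finite. If $R_1=R_*/\lambda$ with $\lambda\ge4$, then $w^\sigma\le2\lambda B\psi$ on $[R_1,\infty)$. Hence \eqref{basic} gives
\[
|Z^\sigma(k)-\alpha k-tk^2|\le\delta B\psi(R)\quad\text{for }R\ge R_*,\qquad\delta=C\big(\lambda\tilde\varepsilon(R_*/\lambda)+\lambda^{-1}\big).
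\]
By \eqref{center}, $|\alpha|\le C+2\delta B$. Thus \eqref{poisson} yields $B\le C(1+|t|R_0+\delta B)$. We fix first $\lambda$ and then $R_*$ so that the last term can be absorbed. For every $R_0\ge R_*$, we have found an integer $\sigma=\sigma(R_0)$ such that
\begin{equation}\label{twoscale}
w^\sigma(R)\le C(1+|t|R_0)\Big(R+\frac{R^2}{R_0}\Big),\qquad R\ge R_*.
\end{equation}

For $(a)$, take $R_0=R_*$. Then apply \eqref{basic} again, with an arbitrarily large $R_1$. Evaluation at $k=4R_1$ gives $|\alpha|\le CR_1$, so $|Z^\sigma(k)/k^2-t|\le C\tilde\varepsilon(R_1)+CR_1/R$. This is the asserted uniform convergence.

For $(b)$, \eqref{twoscale} bounds $Z^0(R_*)+\sigma p(R_*)$ independently of $R_0$. So one value of $\sigma$ occurs along a sequence $R_0\to\infty$, and for this value $w^\sigma(R)=O(R)$. Lemma \ref{key} now applies at all large scales with a fixed integer $\ell$, and Lemma \ref{cauchy}$(a)$ shows that $Z^\sigma(k)/k$ has a real limit. Since $p(k)/k\to1$, so does $Z^0(k)/k$.
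\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsec}

\subsection{Compactness and uniqueness}
Let $m^0$ be the triple of densities of a potential in $\X$. We call a sequence of smooth solutions $q_n$, with primitives satisfying \eqref{Qt}, \emph{admissible for $m^0$} if its densities $m^n(\cdot,0)$ converge to $m^0$ in $L^1_{\rm loc}$ and
\[
\E(k;q_n)\le\varepsilon(k),\qquad k\ge1,
\]
for a function $\varepsilon$ decreasing to $0$. By Lemma \ref{Xlemma}$(ii)$, the sequence in the theorem is admissible if we take $Q_n(x,0)=H_n(x)+\int_0^xb_n$.

\begin{proposition}\label{limit}
Let $q_n$ be admissible for $m^0$, and let $t_n\to t$.
\begin{enumerate}[$(a)$]
\item There are integers $\sigma_n$, all zero on the line, such that along a subsequence
\[
G_n(x+\sigma_n,t_n,k)\to G(x,k)\quad\text{for all }x,k,\qquad h_n(\cdot+\sigma_n,t_n)\to h\quad\text{in }L^2_{\rm loc}.
\]
The first sequence is locally bounded in $(x,k)$.
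\item Let $\tilde G,\tilde h$ be another such limit, for the same $m^0$ and $t$. Then there is an $\alpha\in\R$, zero on the line, such that $\tilde G(x-\alpha,\cdot)=G(x,\cdot)$ and $\tilde h(x-\alpha)=h(x)$ for almost every $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: A priori bounds.} By Lemma \ref{ischain}, the functions $W_n(x,t_n,\cdot)$ form chains with a common constant. On the circle, Proposition \ref{periodic}$(a)$ provides integers $\sigma_n$ with $w_n^{\sigma_n}(R)\le CR^2$.

On the line, apply \eqref{shift} to $[y,x]$ at time $t_n$ and to $[y,0]$ at time $0$, and let $y\to-\infty$. By Lemma \ref{time}$(c)$,
\begin{equation}\label{linebound}
\big|\re\big(W_n(x,t_n,k)-kx-k^2t_n\big)\big|\le CR\varepsilon(R)+C\log R
\end{equation}
for $k\in\Omega$ with $|k|=R\ge2$. Hence \eqref{poisson} gives the same bound on $w_n^{\sigma_n}$, with $\sigma_n=0$.

From now on, the argument $x$ stands for $(x+\sigma_n,t_n)$. By Lemma \ref{weyl}$(c)$, the values of $D_n$ and $\Psi_n$ at the space-time origin converge to limits that depend only on $m^0$. Evaluating the bounded matrix \eqref{Kfactor} at $k=0$, and using $\det D_n=1$, we see that $D_n(0)^{\pm1}$ is bounded. By \eqref{rhobound}, $v_n(x,1)$ is then locally bounded in $x$. So the densities $m_j=\rho_je^{v_j-v_{j+1}}$ are bounded in $L^1_{\rm loc}$. It follows from \eqref{xpart} that $\log\|G_n(x,k)\|\le C(1+|k|^2)$ locally uniformly in $x$, and that $G_n(\cdot,k)$ has locally bounded variation, uniformly in $n$.

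\emph{Step 2: Convergence.} By the theorems of Helly and Vitali, a subsequence of $G_n$ converges for all $x$ and $k$. Then $\Psi_n$, $W_n$, $v_n$, $D_n$, and $N_n$ converge as well. Their limits satisfy \eqref{Gprop}, \eqref{factor}, and the bounds of Lemma \ref{frame}. The conclusion of Lemma \ref{interval} also persists, since the measures $(1+s^2)^{-1}\mu_I$ are tight by \eqref{mubound}.

For $k\ge1$ we have $h_n=u_n(k)-v_n(k)$, where $\|u_n(k)\|_{L^2(\M)}^2\le C\varepsilon(k)$ and $v_n(k)$ converges locally boundedly. Thus $h_n$ converges in $L^2_{\rm loc}$, which proves $(a)$. Moreover,
\begin{equation}\label{recover}
v(\cdot,k)\to-h\quad\text{in }L^2_{\rm loc}\text{ as }k\to+\infty.
\end{equation}

\emph{Step 3: The limit satisfies \eqref{lebesgue} at almost every point.} For $\kappa\in\mathbb N$, let $d_\kappa$ be the pointwise derivative of the nondecreasing function $W(x,\kappa)/\kappa-x$. Its integral over any unit interval is at most $\varepsilon(\kappa)$. So for almost every $x_0$, all the $d_\kappa(x_0)$ exist and $\inf_\kappa d_\kappa(x_0)=0$.

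Fix such a point and a value of $\kappa$, and let $I=[x_0-\ell,x_0+\ell]$ with $\ell\le1$. Apply Lemma \ref{lyap} to $q_n$ on $I$, with $k=R$, $b=0$, and
\[
H(x)=h_n(x)+v_n(x_0,\kappa)=u_n(x,\kappa)-\big(v_n(x,\kappa)-v_n(x_0,\kappa)\big).
\]
The boundary terms involve $v_n(x,R)-v_n(x_0,\kappa)$, which is bounded by $C_\kappa\log R$ by Lemma \ref{frame}. By \eqref{rhobound}, the upper limit as $n\to\infty$ of the oscillation of $v_n(\cdot,\kappa)$ on $I$ is $O(\ell)$. Hence
\[
\limsup_{n\to\infty}\int_IV(H)\,dx\le e^{O(\ell)}\big(2\ell+E_\kappa(I)\big)-2\ell=2\ell\big(d_\kappa(x_0)+o(1)\big)
\]
as $\ell\to0$. Choosing $\kappa$ with $d_\kappa(x_0)$ small gives \eqref{lebesgue}.

\emph{Step 4: Comparison of two limits.} Both limits have the same matrix $\Psi$ at the space-time origin, so
\[
\tilde G(x)G(y)^{-1}=\tilde\Psi(x)\Psi(y)^{-1}.
\]
For fixed $y$, the proof of Lemma \ref{ischain} therefore shows that $Z^x=\tilde W(x,\cdot)-W(y,\cdot)$ is a chain with $w^x(R)=O(R^2)$.

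On the line, \eqref{linebound} gives $\re(\tilde W(0,k)-W(0,k))=o(|k|)$ on $\Omega$, and we put $\alpha=0$. On the circle, the uniformity in Proposition \ref{periodic}$(a)$ gives $\tilde W(0,k)-W(0,k)=o(k^2)$. By Proposition \ref{periodic}$(b)$, this difference is then $\alpha k+o(k)$ for some $\alpha\in\R$.

In both cases, \eqref{shift} shows that $\re(\tilde W(y-\alpha,k)-W(y,k))=o(|k|)$ on $\Omega$ for every $y$. By \eqref{poisson}, $w^{y-\alpha}(R)=o(R)$. Proposition \ref{minimal} and Step 3 now imply that
\[
K(k)=\tilde G(y-\alpha,k)G(y,k)^{-1}
\]
is a polynomial in $k$ for almost every $y$.

\emph{Step 5: The polynomial is constant.} Let $K_dk^d$ be the leading term of $K$. By the symmetry in \eqref{Gprop}, $K_d$ is a diagonal matrix times $S^d$. By \eqref{recover}, there is a sequence $k_i\to+\infty$ along which, for almost every $y$, the vectors $e^{v(y,k_i)}$ and $e^{\tilde v(y-\alpha,k_i)}$ converge to the positive vectors $e^{-h(y)}$ and $e^{-\tilde h(y-\alpha)}$.

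The matrix $K(k_i)$ maps $e^{v(y,k_i)}$ to a multiple of $e^{\tilde v(y-\alpha,k_i)}$. So the nonzero vector $K_de^{-h(y)}$ is a multiple of a positive vector, and $K_d$ is invertible. Since $\det K=1$, it follows that $d=0$, and $K=K(0)=I$. Consequently $\tilde v(y-\alpha,k)=v(y,k)$, and \eqref{recover} gives $\tilde h(y-\alpha)=h(y)$ almost everywhere.
\end{proof}

\subsection{Proof of $(i)$}
By Proposition \ref{limit}, there are functions $Q(\cdot,t)$, depending only on $m^0$, such that $Q_n(\cdot,t_n)\to Q(\cdot,t)$ in $L^2_{\rm loc}$ whenever $t_n\to t$. This means that $Q$ is continuous in $t$ and that $Q_n\to Q$ in $C(\R;L^2_{\rm loc})$. Put $q=Q_x$. The statements about $\bar q_n^2$ follow from \eqref{Qt}. To obtain convergence in $H^{-1}(\R)$, it remains to control the tails.

Let $x_n\to\pm\infty$ and $t_n\to t$. The translates $q_n(\cdot+x_n,\cdot)$, with initial primitives $H_n(x_n+x)+\int_{x_n}^{x_n+x}b_n$, are admissible for $m^0=\one$. We compare them with the zero solution. By Proposition \ref{limit} and the monotonicity of $W$ in $x$,
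\[
W_n(x_n,t_n,1)-W_n(x_n,0,1)-t_n\to0.
\]
By Lemma \ref{time}$(c)$, the left-hand side is, up to sign, the change between times $0$ and $t_n$ of the integral of $V(u_n(\cdot,1))$ over the half-line beyond $x_n$. At time $0$, this integral tends to zero by Lemma \ref{lyap}; the boundary term at $x_n$ tends to zero by Lemma \ref{weyl}$(c)$. Thus
\[
\lim_{X\to\infty}\limsup_{n\to\infty}\sup_{|t|\le T}\int_{|x|>X}V(u_n(x,t,1))\,dx=0.
\]
Finally, $a_n=u_{n,x}-\Pi\rho_n$ at $k=1$. By \eqref{Vfacts}, \eqref{rhobound}, and the inclusion $L^1\subset H^{-1}$, the tails of $q_n(t)$ are uniformly small in $H^{-1}$. \qed

\subsection{Proof of $(ii)$}
If $t_n\to t$, Proposition \ref{limit} shows that the sequence $q_n(t_n)$ is precompact in $H^{-1}(\T)$. It also shows that all limit points, for all admissible sequences, are translates of one another. Call their common class $q(t)$. Then $q_n(t_n)\to q(t)$ in the quotient metric whenever $t_n\to t$. This gives both the continuity of $q$ and the locally uniform convergence. \qed

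\subsection{Proof of $(iii)$}
Continuity with respect to $q_0$ follows from $(i)$ and $(ii)$ by mollifying each term of a convergent sequence and taking a diagonal sequence. Since $\E(1)$ is conserved, Lemma \ref{Xlemma}$(i)$ gives $q(t)\in\X$.

For the group law we need a space-time estimate. Define $\gamma_j$ and $\lambda_j$ by the Taylor expansions
\[
G_{j,j+1}=k\gamma_j+O(k^4),\qquad G_{j,j+2}=k^2\lambda_j+O(k^5),
\]
and put $\Lambda_j=\lambda_j+\lambda_{j-1}-\gamma_{j-1}\gamma_j$. For a smooth solution, \eqref{lax} gives
\[
d\gamma_j=m_j(dx-a_{j+2}\,dt),\qquad d\lambda_j=\gamma_{j+1}\,d\gamma_j+m_jm_{j+1}\,dt.
\]
So the operator $\partial_t+a_{j+2}\partial_x$ annihilates $\gamma_j$ and maps $\Lambda_j$ to $m_j(m_{j+1}+m_{j-1})\ge2m_j^{1/2}$. If $\chi\ge0$ is smooth and $\chi(\gamma_j)$ has compact support in $x$, then \eqref{mt} yields
\begin{equation}\label{virial}
\frac d{dt}\int_\R\chi(\gamma_j)\Lambda_jm_j\,dx\ge2\int_\R\chi(\gamma_j)m_j^{3/2}\,dx.
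\end{equation}

Fix a time $t_0$ and a limit $G$ at this time. Its coefficient $\gamma_j$ is strictly increasing, since $\gamma_j(x')-\gamma_j(x)\ge\int_x^{x'}m_j$ by Fatou's lemma. Given $X\ge1$, choose $\chi$ equal to $1$ on $[\gamma_j(-X-1),\gamma_j(X+1)]$ and supported in $(\gamma_j(-X-2),\gamma_j(X+2))$. By Proposition \ref{limit} and monotonicity, the following holds for large $n$ and for $t$ near $t_0$. The function $\chi(\gamma_j^n(\cdot,t))$ has compact support, $\Lambda_j^n$ is uniformly bounded on this support, and $\chi(\gamma_j^n)=1$ on $[-X,X]$, or on a translate of this interval if $\M=\T$. As $\int\chi(\gamma_j^n)m_j^n\,dx=\int\chi$, inequality \eqref{virial} bounds
\[
\iint\chi(\gamma_j^n)(m_j^n)^{3/2}\,dx\,dt
\]
over a neighborhood of $t_0$, uniformly in $n$. On the circle, the translated interval is at a bounded distance from $\sigma_n$, because $W_n(\cdot,1)$ is bounded at both places and $W_{n,x}(\cdot,1)\ge1$. The bound then extends to any fixed number of adjacent periods, since $m_j^n(x+1)/m_j^n(x)$ is a convergent sequence of constants.

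By Fatou's lemma and a countable covering, almost every $t$ has the following property: for each $j$ and each bounded interval, a subsequence of $m_j^n(\cdot+\sigma_n,t)$ is bounded in $L^{3/2}$ on that interval. A further subsequence converges in measure, and hence in $L^1$. Thus the limit at time $t$ satisfies $\partial_x\gamma_j=m_j$ in the sense of distributions. By Proposition \ref{limit}$(b)$, this property does not depend on the subsequence.

For such $t$, take the subsequence of Proposition \ref{limit}$(a)$ with $t_n=t$. The integrals of $m_j^n(\cdot+\sigma_n,t)$ over intervals converge to those of $m_j$, so the densities converge in $L^1_{\rm loc}$ by Scheff\'e's lemma. The solutions $q_n(\cdot+\sigma_n,t+\cdot)$ are therefore admissible for the densities of $q(t)$. Comparing them, by Proposition \ref{limit}, with the solutions generated by mollifications of $q(t)$ gives the group law. \qed

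\appendix

\section{Proof of Lemma \ref{key}}\label{app}
The proof iterates the following observation.

\begin{lemma}\label{onestep}
There are absolute constants $0<3\theta\le\eta<1$ with the following property. Let $M\ge10$, $s_0\in\R$, and $r,B>0$. Let $f$ be harmonic on
\[
\{z:|z-s_0|<4r,\ \im z>r/M\},
\]
with $f\le B$ and $f(s_0+ir)=(1-\eta)B$. Extend $|f|$ evenly in $\im z$, and by zero for $|\im z|\le r/M$. Then the mean of $|f|$ over any disk of radius $2r$ centered on the segment $[s_0,s_0+ir]$ is at most $(1-3\theta)B$.
\end{lemma}

\begin{proof}
We may assume that $s_0=0$ and $r=B=1$. The function $\varphi=1-f$ is positive and harmonic, with $\varphi(i)=\eta$. By Harnack's inequality, $\varphi\ge c\eta$ on the disk $|z-i|<1/2$. By the Herglotz representation, the integral of $\varphi$ over each horizontal segment in $|z|\le3$ is at most $C\eta$, and $\varphi(z)\le C\eta/(\im z-1/M)$ there.

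So the part of $\{\varphi>1\}$ in $|z|\le3$ lies in a strip of height $C\eta$, and the integral of $\varphi$ over it is at most $C\eta^2$. Since $|f|\le1-\varphi+2\varphi1_{\{\varphi>1\}}$, the mean in question is at most $1-c\eta+C\eta^2$. It remains to choose $\eta$ small.
\end{proof}

We turn to Lemma \ref{key}. Write $x_0$ for the center of $I$, and put
\[
M=\ell R,\qquad\Delta=\log R+\log^2M.
\]
For $C_0$ large we have $M\ge\max\{10,\log R\}$.

\emph{Step 1: Preliminary bounds.} The mean of $|\mathsf C(k,s)|$ over the disk $|k|\le16R$ is at most $CR/(s^2+R^2)$. By \eqref{mubound} and Definition \ref{chain}$(c)$, the mean of $|\re Z^x|$ over this disk is at most $CM$ for every $x\in I$. Since $U^x$ is subharmonic, $w^x(8R)\le CM$, and so
\begin{equation}\label{crude}
|\re Z^x(k)|\le C(M+L(k)),\qquad x\in I,\quad|k|\le8R.
\end{equation}

Let $k=s+i\tau$, where $R/2\le|s|\le5R$ and $0<\tau\le R/20$. By \eqref{JC}, we have $J\mathsf C(k,s')\ge0$ if $ss'\ge0$, while $|J\mathsf C(k,s')|\le C\tau/(s'^2+R^2)$ if $ss'<0$. Hence \eqref{mubound} gives a constant $C_1$ such that the function $\Theta(x)=x-C_1(Z^x(R)/R-x)$ satisfies
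\begin{equation}\label{mono}
JZ^{x'}(k)-JZ^x(k)\ge\sqrt3\,\tau\big(\Theta(x')-\Theta(x)\big)-CL(k),\qquad x<x'.
\end{equation}

Take $c_0=1/(2C_1)$. Then $\Theta(x_0)-\Theta(x_0-\ell)\ge\ell/2$. Also $\Theta(x')-\Theta(x)\le x'-x$ for $x<x'$, so $\Theta$ cannot skip a value while increasing. We can therefore choose $x_0>x_1>\dots\ge x_0-\ell$ such that
\[
\Theta(x_n)-\Theta(x_{n+1})=\delta_n:=\tfrac14\theta\ell(1-\theta)^{n/2}.
\]

\emph{Step 2: Iteration.} Let $n_*$ be the least integer with $(1-\theta)^{n_*}M\le1$, and set
\[
B_n=\frac{5M}{C_0}(1-\theta)^n,\qquad r_n=\frac{2B_n}{\delta_n},\qquad d_n=4\sum_{i<n}r_i,\qquad\tau_n=RM^{n-n_*-2}.
\]
The numbers $r_n$ decay geometrically, and we fix $C_0$ so large that $d_n\le R/20$ for all $n$. For $0\le n\le n_*$, let
\[
\mathcal R_n=\{s+i\tau:R/2+d_n\le|s|\le5R-d_n,\ \tau_n\le\tau\le R/20\}.
\]
Since $n_*\le C\log M$, we have $L\le C\Delta$ on $\mathcal R_0$. Let $C_2$ be a large constant. We claim that there is an index $n\le n_*$ such that
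\begin{equation}\label{goal}
JZ^{x_n}\le C\Delta\quad\text{on }\mathcal R_n.
\end{equation}
On $\mathcal R_0$ we have $JZ^{x_0}\le4M/C_0+C\Delta$. This proves the claim if $B_0\le C_2\Delta$, and otherwise it gives $JZ^{x_0}\le B_0$. It now suffices to show that if $B_n>C_2\Delta$ and $JZ^{x_n}\le B_n$ on $\mathcal R_n$, then $f=JZ^{x_{n+1}}$ is at most $B_{n+1}$ on $\mathcal R_{n+1}$.

By \eqref{mono}, $f\le B-\sqrt3\,\delta_n\tau$ on $\mathcal R_n$, where $B=B_n+C\Delta\le2B_n$. Suppose that $f(z_0)>(1-2\theta)B$ at a point $z_0\in\mathcal R_{n+1}$ with real part $s_0$. As $f<0$ at heights $\tau\ge r_n$, there is an $r\in(\im z_0,r_n)$ with $f(s_0+ir)=(1-\eta)B$. The domain in Lemma \ref{onestep} is contained in $\mathcal R_n$, because $r/M\ge\tau_n$.

Apply the sub-mean inequality of Definition \ref{chain}$(b)$ on the disk of radius $2r$ centered at $z_0$. By \eqref{crude}, the strip $|\im z|\le r/M$ contributes at most $C\Delta$ to the mean. Lemma \ref{onestep} thus gives
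\[
(1-2\theta)B<f(z_0)\le(1-3\theta)B+C\Delta,
\]
which is impossible if $C_2$ is large. Hence $f\le(1-2\theta)B\le B_{n+1}$ on $\mathcal R_{n+1}$, and \eqref{goal} follows.

\emph{Step 3: Passage to the axis.} Let $\tau_*=RM^{-2}$. By \eqref{mono}, the function $x\mapsto JZ^x(s+i\tau_*)$ is nondecreasing on $I$ up to an error $C\Delta$, for $R/2\le|s|\le5R$. In particular, $JP_I(s+i\tau_*)\ge-C\Delta$ for these $s$.

For $R\le|s|\le4R$, \eqref{goal} now gives $JZ^{x_0-\ell}(s+i\tau_*)\le C\Delta$. The same argument, applied to $-JZ^x$ on the right half of $I$, gives $JZ^{x_0+\ell}(s+i\tau_*)\ge-C\Delta$. Therefore
\begin{equation}\label{height}
|JZ^{x_0}(s+i\tau_*)|\le JP_I(s+i\tau_*)+C\Delta,\qquad R\le|s|\le4R.
\end{equation}

Let $Z$ be $Z^{x_0}$ or $P_I$. By \eqref{crude} and \eqref{modulus}, $JZ$ is the real part of an analytic function $Y$ with $|Y(s+i\tau)|\le CM(R/\tau)^{1/2}$ for $R/2\le|s|\le5R$ and $0<\tau\le\tau_*$. If $\chi$ is supported in this range of $s$ and $|\chi'|\le C/R$, then
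\[
\Big|\partial_\tau\int Y(s+i\tau)\chi(s)\,ds\Big|=\Big|\int Y(s+i\tau)\chi'(s)\,ds\Big|\le CM\Big(\frac R\tau\Big)^{1/2}.
\]
So $\int JZ(s+i\tau_*)\chi(s)\,ds$ differs from $\langle JZ,\chi\rangle$ by at most $CR$. Apply this to $Z^{x_0}$ with $\chi\in\mathcal T_R$, and to $P_I$ with a cutoff that takes values in $[0,1]$ and equals $1$ for $R\le|s|\le4R$. Since the boundary value of $JP_I$ is $\mu_I$, the lemma follows from \eqref{height}. \qed

\end{document}
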